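\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\gl}{\mathrm{gl}_1}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\infl}{inf}
\DeclareMathOperator{\can}{can}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
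\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the Strict Units of Flat $\E_\infty$-Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for arbitrary abelian groups $A$ and $B$, the space of $\E_\infty$-ring maps $\Sph[A]\to\Sph[B]$ is the set $\Hom(A,B)$. This removes the finite generation hypothesis from a theorem of Carmeli, Nikolaus and Yuan. More generally, we compute the strict units of every $\E_\infty$-ring which is flat over the sphere. They form a discrete group, consisting of the units $x$ which satisfy $\varphi(x)=x^p$ after completion at each prime $p$, where $\varphi$ is the Frobenius. The proof shows that the obstructions to strictifying a unit are governed by an operator of Artin--Schreier type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A unit of an $\E_\infty$-ring commutes with itself only up to coherent homotopy, and a strict unit is one for which these homotopies have been trivialized. In this paper we determine the strict units of all $\E_\infty$-rings that are flat over the sphere. The main point is that the higher obstructions to strictness behave like formally \'etale objects: they cannot see any direction in which the Frobenius vanishes.

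\subsection{Overview}

The space of \emph{strict units} of an $\E_\infty$-ring $R$ is
\[
\Gm(R):=\Map_{\CAlg}(\Sph[\Z],R)\simeq\Map_{\Sp}(\Z,\gl R).
\]
It is hard to compute because $\Sph[\Z]$ is far from free, so that every homotopy group of $R$ can contribute obstructions and choices. Carmeli \cite{Car23} showed that the strict units of the spherical Witt vectors $\mathbb W(k)$ of a perfect $\F_p$-algebra $k$ form the discrete group $k^\times$. Carmeli, Nikolaus and Yuan \cite{CNY} then proved that the spherical group ring functor is fully faithful on \emph{finitely generated} abelian groups. Their proof passes through chromatic homotopy theory, and also computes the strict units of $R[A]$ in terms of those of $R$ when $A$ is a finite $p$-group and $R$ is $p$-completely chromatically complete.

This leaves the question of whether finite generation is needed, which to our knowledge has remained open. One cannot simply pass to a filtered colimit, since $\Sph[\Z]$ is not a compact $\E_\infty$-ring. In fact, the $p$-completion of $\Sph[\Z/p^\infty]$ has many strict units which do not come from the group, see Example~\ref{ex:prufer}. Nevertheless, the integral statement holds in general.

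\begin{mainthm}\label{thm:A}
For all abelian groups $A$ and $B$, the natural map
\[
\Hom(A,B)\longrightarrow\Map_{\CAlg}(\Sph[A],\Sph[B])
\]
is an equivalence.
\end{mainthm}

We deduce this from a statement in which the target need not be a group ring. Let us fix a prime $p$ and the following terminology.

\begin{definition}\label{def:flat}
A connective spectrum $E$ is \emph{flat} if $\Z\otimes E$ is a torsion-free abelian group. It is \emph{$p$-flat} if it is $p$-complete and $\F_p\otimes E$ is discrete. An $\E_\infty$-ring is flat or $p$-flat if its underlying spectrum is.
\end{definition}

By the Segal conjecture, a $p$-flat $\E_\infty$-ring $R$ has a natural endomorphism $\varphi$ which lifts the Frobenius of $\pi_0R/p$. We say that a unit $x\in\pi_0R$ has \emph{rank one} if $\varphi(x)=x^p$. It is known from \cite{Car23,CNY} that strict units have rank one. We show that this is the only obstruction and that there are no choices.

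\begin{mainthm}\label{thm:B}
Let $R$ be a $p$-flat $\E_\infty$-ring. Then $\Gm(R)$ is discrete, and the map $\Gm(R)\to(\pi_0R)^\times$ identifies it with the group of units of rank one. More generally, for every abelian group $A$, each ring map $\Z[A]\to\pi_0R$ which commutes with the Frobenius lifts has a contractible space of lifts to an $\E_\infty$-map $\Sph[A]\to R$.
\end{mainthm}

There is no restriction on $p$, and $\pi_0R$ need not be finitely generated, smooth or reduced. The integral version is Theorem~\ref{thm:integral}.

One step of our method has a parallel in Riedel's work \cite{Rie23} on lifting $\E_\infty$-coalgebras to the spherical Witt vectors. Following Mandell \cite{Man01} and Bachmann--Burklund \cite{BB}, the chains on an Eilenberg--MacLane space are cut out of a cofree coalgebra by the Artin--Schreier map $F-1$. Riedel's argument is that $F$ vanishes in square zero directions, so that only the invertible term $-1$ survives there and deformations are unique. We use none of the theorems of \cite{Rie23}, but we run a similar argument on the conditions for a unit to be strict. These conditions are recorded by the following spectrum.

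\begin{construction}
Let $\tau\colon\Sph[BC_p]\to\Sph$ be the transfer minus $p$ times the collapse map. The tensor powers of $\tau$ make the spectra $(\gl R)^{BC_p^I}$, for $I$ a finite set of positive integers, into an infinite cube. We define the \emph{obstruction spectrum} of $R$ as the total fiber
\[
H(R):=\tfib\big(I\mapsto\tau_{\geq1}(\gl R)^{BC_p^I}\big).
\]
\end{construction}

The homotopy groups of this cube form cochain complexes with differential of the shape $d+\varphi\cdot P$. Here $d$ is the linear differential of the additive cube and $P$ is a power operation. We show that $d$ admits a contraction, so that it can play the role of the term $-1$ in the Artin--Schreier map. The complex is therefore contractible wherever $\varphi$ vanishes, which gives our third theorem.

\begin{mainthm}\label{thm:C}
For every $p$-flat $\E_\infty$-ring $R$, both $\varphi$ and $\varphi-p$ act on $H(R)$ as equivalences.
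\end{mainthm}

On the other hand, $\varphi-p$ acts as zero on strict units. This is because $\Sph[\Z]$ is a coalgebra of chains, so that its Frobenius can be read off from the diagonal. Theorem~\ref{thm:B} follows by comparing the two statements.

The identity $\varphi=p$ on strict units is taken from \cite{Car23,CNY}. The map $\tau$ is a version of the map of Kahn and Priddy \cite{KP}, and our cube is a substitute for the filtration of $\Z$ by symmetric products of the sphere \cite{MP}. The only deep input is the Segal conjecture for elementary abelian $p$-groups. In particular, we obtain new proofs of the computations of $\Gm(\mathbb W(k))$ and of $\Gm(\Sph[B])$ for finitely generated $B$.

\subsection*{Outline}
In Section~\ref{sec:frob} we review $p$-flat spectra, power operations and the Frobenius. In Section~\ref{sec:cube} we construct the transfer cube, contract it in the additive case, and prove Theorem~\ref{thm:C}. In Section~\ref{sec:units} we compute strict units, first $p$-adically and then integrally, and apply the result to group rings.

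\subsection*{Conventions}
\begin{itemize}
\item[(1)] We work with $\infty$-categories throughout. We write $\Map$ for mapping spaces and $\map$ for mapping spectra, and we regard abelian groups as spectra.
\item[(2)] For a space $X$ and a spectrum $E$ we put $\Sph[X]=\Sigma^\infty_+X$, $E^X=\map(\Sph[X],E)$ and $E^0(X)=\pi_0E^X$. The $p$-complete sphere is $\Sph_p$.
\item[(3)] A spectrum is $0$-truncated if its homotopy groups vanish in positive degrees.
\item[(4)] We use the adjunction $\Map_{\CAlg}(\Sph[\Omega^\infty M],R)\simeq\Map_{\Sp}(M,\gl R)$ for connective $M$, see \cite{ABGHR}. Thus $\Gm(R)$ underlies the $\Z$-module $\tau_{\geq0}\map(\Z,\gl R)$.
\item[(5)] We denote the transfer of the covering $EC_p\to BC_p$ by $\tr\colon\Sph[BC_p]\to\Sph$. The maps $E^X\to E^{X\times BC_p}$ induced by the transfer and by the projection are written $\tr$ and $\infl$.
\end{itemize}

\section{Review of the Frobenius}\label{sec:frob}

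In this section we collect the known results that we need. We extend the Segal conjecture from the sphere to $p$-flat spectra, use it to define the Frobenius of a $p$-flat $\E_\infty$-ring, and determine how the Frobenius acts on strict units.

\subsection{Flat spectra and the Segal conjecture}

\begin{lemma}\label{lem:retract}
Let $E$ be a $p$-flat spectrum. Then $\pi_0E$ is torsion-free and $E$ is a retract of a product of copies of $\Sph_p$.
\end{lemma}

\begin{proof}
Lift a basis $J$ of $H_0(E;\F_p)=\pi_0E/p$ to $\pi_0E$. The resulting map $(\bigoplus_J\Sph)^\wedge_p\to E$ is an isomorphism on mod $p$ homology between connective $p$-complete spectra, and hence an equivalence. This proves the first claim. Since the spectrum $\F_p$ is of finite type, we have $\F_p\otimes\prod_J\Sph_p\simeq\prod_J\F_p$. So $\prod_J\Sph_p$ is $p$-flat as well. The map $E\to\prod_J\Sph_p$ is injective on mod $p$ homology, and extending $J$ to a basis of $\prod_J\F_p$ exhibits it as the inclusion of a summand.
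\end{proof}

Let $V$ be an elementary abelian $p$-group and $T$ a finite $V$-set with a commuting action of a finite group $\Gamma$. Then $T$ defines a finite covering of $BV\times B\Gamma$. Its transfer, followed by the collapse map, is adjoint to a map
\[
[T]\colon\Sph[B\Gamma]\longrightarrow\Sph^{BV}.
\]
Transfers are compatible with composition and pullback of coverings. Hence $\tr\circ[T]$ is the map attached to the induced $(V\times C_p)$-set $T\times C_p$, and $\infl\circ[T]$ is the map attached to $T$ with trivial action of $C_p$. Similarly, precomposition with a map $B\Gamma'\to B\Gamma$ induced by a homomorphism restricts the action.

\begin{theorem}[Lin, Gunawardena, Adams--Gunawardena--Miller]\label{thm:segal}
For a subgroup $W\leq V$, let $\Gamma=V/W$ act on $T=V/W$ by translation. The resulting map
\[
\bigoplus_{W\leq V}\Sph[B(V/W)]^\wedge_p\longrightarrow\Sph_p^{BV}
\]
is an equivalence. For $V=C_p$, this amounts to saying that the canonical map $\Sph_p\to\Sph_p^{tC_p}$ is an equivalence.
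\end{theorem}

\begin{proof}
See \cite{Lin80,Gun} for $V=C_p$ and \cite{AGM} in general.
\end{proof}

In particular, $\pi_j\Sph_p^{BV}$ is a finitely generated $\Z_p$-module, which is finite for $j\geq1$. Moreover, $\pi_0\Sph_p^{BC_p}$ is free on $1$ and $\beta:=\tr(1)$.

\begin{corollary}\label{cor:segal}
Let $E$ be a $p$-flat spectrum.
\begin{enumerate}
\item The map $\pi_0E\otimes_{\Z_p}\pi_j\Sph_p^{BV}\to\pi_jE^{BV}$ is bijective for all $j$ and $V$.
\item The canonical map $\can\colon E\to E^{tC_p}$ for the trivial action is an equivalence.
\end{enumerate}
\end{corollary}

\begin{proof}
Both maps are natural in $E$, so by Lemma~\ref{lem:retract} we may take $E=\prod_J\Sph_p$. Tensoring with a finitely generated $\Z_p$-module commutes with products, which gives (1). Homotopy fixed points commute with all products. Homotopy orbits commute with products of connective spectra, because $BC_p$ has finite skeleta. So (2) follows from Theorem~\ref{thm:segal}.
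\end{proof}

Part (2) is known, see \cite{CNY} and, for more general statements, \cite{Sub26}. Passing to retracts of products is the device used in \cite{Nik26}, where it is attributed to P\"utzst\"uck.

\subsection{Power operations and the Frobenius}

For an $\E_\infty$-ring $R$ and a space $X$, let
\[
P\colon R^0(X)\longrightarrow R^0(X\times BC_p)
\]
be the $p$-th power operation. It is natural in $R$ and in $X$, and has the following standard properties.
\begin{itemize}
\item[(P1)] We have $P(0)=0$, $P(1)=1$ and $P(xy)=P(x)P(y)$. The restriction of $P(x)$ to $X$ is $x^p$.
\item[(P2)] We have $P(x+y)=P(x)+P(y)+\tr\big(\sum_{0<k<p}\frac1p\binom pk x^ky^{p-k}\big)$.
\item[(P3)] On the group of units $R^0(X)^\times=(\gl R)^0(X)$, the map $P$ is the transfer of the cohomology theory $\gl R$.
\end{itemize}
For the first two, see \cite[Chapter VIII]{BMMS}. The third is the description of the transfer of an infinite loop space by its structure maps \cite{KP}, applied to $\Omega^\infty\gl R$. We also use the projection formula $\beta y=\tr(y|_X)$ for $y\in R^0(X\times BC_p)$.

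\begin{construction}\label{con:frob}
The Tate-valued Frobenius \cite[Section IV.1]{NS} is the natural $\E_\infty$-map
\[
R\longrightarrow(R^{\otimes p})^{tC_p}\longrightarrow R^{tC_p}
\]
given by the Tate diagonal followed by multiplication. It sends $r\in\pi_0R$ to the image of $P(r)$. If $R$ is $p$-flat, we compose it with $\can^{-1}$ to obtain the \emph{Frobenius} $\varphi\colon R\to R$. This is a natural endomorphism of the identity on the category of $p$-flat $\E_\infty$-rings. We also write $\varphi$ for the map it induces on any object that depends functorially on $R$.
\end{construction}

\begin{lemma}\label{lem:power}
Let $R$ be $p$-flat and $r\in\pi_0R$. There is a unique $\delta(r)\in\pi_0R$ with $\varphi(r)=r^p+p\delta(r)$, and
\[
P(r)=\varphi(r)-\delta(r)\beta.
\]
In particular, $P(r)$ equals the constant class $r^p$ if and only if $\varphi(r)=r^p$.
\end{lemma}

\begin{proof}
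By Corollary~\ref{cor:segal} we can write $P(r)=a+b\beta$ for unique $a,b\in\pi_0R$. Transfers vanish in the Tate construction, so $a=\varphi(r)$. Restricting to the base point gives $r^p=\varphi(r)+pb$. Uniqueness of $\delta(r)$ and the last claim hold because $\pi_0R$ is torsion-free.
\end{proof}

\begin{proposition}\label{prop:monoid}
Let $M$ be a commutative monoid. The Frobenius of $\Sph[M]^\wedge_p$ is, as an $\E_\infty$-map, induced by the homomorphism $m\mapsto m^p$.
\end{proposition}

\begin{proof}
This is the argument of \cite[Lemma IV.3.1]{NS}. Consider the category of sets of cardinality below a large infinite bound, with its cartesian monoidal structure. The functor $Y\mapsto\Sph[Y]$ is the unit for Day convolution, and hence the initial lax symmetric monoidal functor from this category to spectra. So any two lax symmetric monoidal transformations $\Sph[Y]\to(\Sph[Y]^{\otimes p})^{tC_p}$ are homotopic. The Tate diagonal is one, and the comultiplication of the coalgebra $\Sph[Y]$, which comes from the diagonal $Y\to Y^p$, induces another.

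It follows that the Tate-valued Frobenius of $\Sph[M]$ is induced by the $C_p$-equivariant map of commutative monoids $M\to M^p\to M$, where source and target have the trivial action. As $M$ is discrete, this is the map $m\mapsto m^p$ with its trivial equivariant structure. The claim follows by naturality for $\Sph[M]\to\Sph[M]^\wedge_p$.
\end{proof}

\begin{corollary}\label{cor:phip}
If $R$ is $p$-flat, then $\varphi$ acts as multiplication by $p$ on $\pi_i\map(\Z,\gl R)$ for all $i\geq0$.
\end{corollary}

\begin{proof}
We have $\Gm(R)\simeq\Map_{\CAlg}(\Sph[\Z]^\wedge_p,R)$, and $\Sph[\Z]^\wedge_p$ is $p$-flat. By naturality, postcomposition with the Frobenius of $R$ is homotopic to precomposition with the Frobenius of $\Sph[\Z]^\wedge_p$. By Proposition~\ref{prop:monoid} the latter is multiplication by $p$. Freely homotopic maps of infinite loop spaces agree on homotopy groups.
\end{proof}

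\section{The transfer cube}\label{sec:cube}

We now construct a spectrum $C_\infty$ which is built from classifying spaces of elementary abelian $p$-groups and which detects maps out of $\Z$. Maps from $C_\infty$ are computed by a cube. We show that this cube is contractible for the sphere, and that for $\gl R$ it differs from a contractible one only by terms involving the Frobenius.

\subsection{Cubes of transfers}

\begin{construction}\label{con:C}
Let $\varepsilon\colon\Sph[BC_p]\to\Sph$ be the collapse map, put $\tau=\tr-p\varepsilon$, and let $C$ be the cofiber of $\tau$. Using the map $\Sph\to C$, we form
\[
C_\infty:=\operatorname{colim}\big(\Sph\to C\to C^{\otimes2}\to C^{\otimes3}\to\cdots\big).
\]
Since $\tau$ vanishes on $\pi_0$, the spectrum $C_\infty$ is connective and $\Sph\to C_\infty$ is an isomorphism on $\pi_0$.
\end{construction}

\begin{lemma}\label{lem:detect}
For every spectrum $E$, the map
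\[
q\colon\map(\Z,\map(C_\infty,E))\longrightarrow\map(\Z,E)
\]
induced by $\Sph\to C_\infty$ has a section which is natural in $E$.
\end{lemma}

\begin{proof}
The map $\Z\to\Z\otimes C_\infty$ has the retraction $\Z\otimes C_\infty\to\Z\otimes\Z\to\Z$, obtained from the truncation $C_\infty\to\pi_0C_\infty=\Z$.
\end{proof}

By a \emph{cube} we mean a functor $I\mapsto X_I$ from the poset of finite sets of positive integers to spectra. Its total fiber $\tfib X$ is the limit over $n$ of the total fibers of the restrictions to subsets of $\{1,\dots,n\}$. The functor $\tfib$ preserves limits. We need two facts, both of which follow from the corresponding facts for finite cubes by passing to the limit.
\begin{itemize}
\item[(T1)] If every $X_I$ is $0$-truncated, then so is $\tfib X$, and $\pi_0\tfib X$ is the kernel of $\pi_0X_\emptyset\to\prod_i\pi_0X_{\{i\}}$.
\item[(T2)] If every $X_I$ is an abelian group, with edge maps $d_i\colon X_I\to X_{I\cup\{i\}}$, then $\tfib X$ is represented by the cochain complex with $\prod_{|I|=k}X_I$ in cohomological degree $k$ and differential $\sum_i\partial_i$.
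\end{itemize}
In (T2), the operator $\partial_i$ vanishes on $X_I$ for $i\in I$. For $i\notin I$ it is $(-1)^{s(I,i)}d_i$, where $s(I,i)$ is the number of elements of $I$ smaller than $i$.

\begin{construction}\label{con:cube}
Write $V_I=C_p^I$, so that $\Sph[BV_I]=\Sph[BC_p]^{\otimes I}$. Tensoring copies of the arrow $\tau$ makes these spectra into a contravariant cube. For a spectrum $E$ we obtain the \emph{transfer cube} $I\mapsto E^{BV_I}$. Its edge in the direction $i$ is $\tr_i-p\cdot\infl_i$, where the subscript names the added factor $C_p$. The total cofiber of the $n$-th tensor power of $\tau$ is $C^{\otimes n}$, and hence
\[
\tfib\big(I\mapsto E^{BV_I}\big)\simeq\map(C_\infty,E).
\]
\end{construction}

\subsection{The additive cube}

Fix $j\geq0$. We write $A_I=\pi_j\Sph_p^{BV_I}$, with edge maps $d_i=\tr_i-p\cdot\infl_i$, and let $(A^\bullet,d)$ be the associated cochain complex.

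\begin{lemma}\label{lem:retractions}
There are homomorphisms $r_i\colon A_{I\cup\{i\}}\to A_I$, for $i\notin I$, such that $r_id_i=1$ and such that $r_i$ commutes with $d_l$ and $r_l$ for all $l\neq i$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:segal} we have
\[
A_I=\bigoplus_{W\leq V_I}\pi_j\Sph[B(V_I/W)]^\wedge_p.
\]
The discussion before that theorem describes the edge maps in these terms. The map $\tr_i$ sends the summand of $W$ to the summand of the same subgroup $W\leq V_{I\cup\{i\}}$, by the inclusion $V_I/W\to V_I/W\times C_p$. The map $\infl_i$ identifies the summand of $W$ with the summand of $W\times C_p$.

Define $r_i$ on the summand of $W\leq V_{I\cup\{i\}}$ as follows. If the $i$-th coordinate vanishes on $W$, so that $W\leq V_I$, it is induced by the projection $V_I/W\times C_p\to V_I/W$. Otherwise it is zero. Then $r_i\tr_i=1$ and $r_i\infl_i=0$, so $r_id_i=1$.

For $l\neq i$, the maps $\tr_l$ and $\infl_l$ do not change whether the $i$-th coordinate vanishes on $W$, and neither does $r_l$ on the summands where it is nonzero. When that coordinate does vanish, these maps act as the identity on the $i$-th factor $C_p$ of the quotient group, and so they commute with projecting it away. This gives the commutation relations.
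\end{proof}

\begin{proposition}\label{prop:additive}
The complex $(A^\bullet,d)$ has a contraction $h$ of the form
\[
(hx)_I=h_I\big(x_{I\cup\{m(I)\}}\big),
\]
where $m(I)$ is the least positive integer not in $I$ and $h_I\colon A_{I\cup\{m(I)\}}\to A_I$ is a homomorphism.
\end{proposition}

\begin{proof}
Let $\rho_i$ be the operator on $A^\bullet$ which is $(-1)^{s(I,i)}r_i$ on $A_{I\cup\{i\}}$ for $i\notin I$, and which is zero on the components not containing $i$. By Lemma~\ref{lem:retractions}, the operators $\partial_i$ and $\rho_i$ anticommute with $\partial_l$ and $\rho_l$ for $l\neq i$. Hence
\[
e_i:=1-(d\rho_i+\rho_id)=1-(\partial_i\rho_i+\rho_i\partial_i).
\]
The first expression shows that $e_i$ commutes with $d$. The second shows that it preserves each $A_I$ and vanishes on $A_I$ for $i\notin I$. Put
\[
h=\sum_{m\geq1}e_1\cdots e_{m-1}\rho_m.
\]
The $m$-th term contributes to the component $I$ only if $1,\dots,m-1\in I$ and $m\notin I$. So $h$ is well defined and has the stated form. Finally,
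\[
dh+hd=\sum_{m\geq1}e_1\cdots e_{m-1}(1-e_m)=1,
\]
since the sum telescopes and $e_1\cdots e_m$ vanishes on $A_I$ for $m\geq m(I)$.
\end{proof}

\begin{remark}
Together with Lemma~\ref{lem:detect}, this recovers the theorem of Lin and Margolis \cite{Lin76,Mar} that $\map(\Z,\Sph_p)=0$. What matters below is that the vanishing is witnessed by an explicit contraction on homotopy groups.
\end{remark}

\subsection{The multiplicative cube}

Let $R$ be a $p$-flat $\E_\infty$-ring and let $j\geq1$. For a space $X$, we view $\pi_jR^X$ as the kernel of the restriction $R^0(S^j\times X)\to R^0(X)$. This ideal has square zero, because it is the reduced cohomology of a suspension. The map $a\mapsto1+a$ identifies it with $\pi_j(\gl R)^X$. By Corollary~\ref{cor:segal} we thus have isomorphisms
\begin{equation}\label{eq:ident}
\pi_j(\gl R)^{BV_I}\cong\pi_jR^{BV_I}\cong\pi_0R\otimes A_I,
\end{equation}
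which are natural in $R$. In particular, $\varphi$ acts on these groups as $\varphi\otimes1$. However, the isomorphisms are not compatible with the edge maps, and the following proposition measures the failure.

\begin{proposition}\label{prop:formula}
There are homomorphisms $P_i\colon A_I\to A_{I\cup\{i\}}$ such that, under \eqref{eq:ident}, the edge of the transfer cube of $\gl R$ in the direction $i$ is
\[
1\otimes d_i+\varphi\otimes P_i.
\]
\end{proposition}

\begin{proof}
Let $X=BV_I$. By (P1) and naturality, the power operation on $R^0(S^j\times X)$ restricts to a map $P\colon\pi_jR^X\to\pi_jR^{X\times BC_p}$. It is additive by (P2), since all products of elements of $\pi_jR^X$ vanish. Let $P_i$ be this map for the ring $\Sph_p$.

For $a\in\pi_jR^X$, we have $a^2=0$, so (P2) gives $P(1+a)=1+P(a)+\tr(a)$. By (P3), the edge map sends $1+a$ to
\[
P(1+a)\cdot(1+\infl(a))^{-p}=1+\tr(a)-p\cdot\infl(a)+P(a).
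\]
Now let $a=r\alpha$ with $r\in\pi_0R$ and $\alpha\in A_I$. The terms $\tr(a)-p\cdot\infl(a)$ give $r\cdot d_i\alpha$. For the last term, Lemma~\ref{lem:power} yields
\[
P(r\alpha)=P(r)P(\alpha)=\varphi(r)P(\alpha)-\delta(r)\,\beta P(\alpha).
\]
By the projection formula and (P1), we have $\beta P(\alpha)=\tr(\alpha^p)=0$. Thus $P(r\alpha)=\varphi(r)\cdot P_i\alpha$, as required.
\end{proof}

We can now apply the Artin--Schreier argument. Recall that $H(R)$ is the total fiber of the cube $I\mapsto\tau_{\geq1}(\gl R)^{BV_I}$.

\begin{theorem}\label{thm:etale}
Let $R$ be a $p$-flat $\E_\infty$-ring. Then $\varphi$ and $\varphi-p$ are self-equivalences of $H(R)$.
\end{theorem}

\begin{proof}
Since $\tfib$ preserves limits, the Postnikov towers of the vertices express $H(R)$ as the limit of a tower. By (T2), its $j$-th layer is a shift of the cochain complex $K^\bullet$ of the cube $I\mapsto\pi_j(\gl R)^{BV_I}$. So, for the statement about $\varphi$, it suffices to show that the chain map $\Phi=\varphi\otimes1$ is a quasi-isomorphism of
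\[
K^k=\prod_{|I|=k}\pi_0R\otimes A_I
\]
for each $j\geq1$.

By Proposition~\ref{prop:formula}, the differential of $K^\bullet$ is
\[
D=(1\otimes d)+\Phi\circ(1\otimes P_\bullet),
\]
where $P_\bullet$ is the signed sum of the $P_i$. Each component of $d$, of $P_\bullet$ and of the contraction $h$ from Proposition~\ref{prop:additive} involves only finitely many of the groups $A_I$. Hence $1\otimes d$, $1\otimes P_\bullet$ and $1\otimes h$ are well defined on $K^\bullet$. They commute with $\Phi$, and
\[
(1\otimes d)(1\otimes h)+(1\otimes h)(1\otimes d)=1.
\]
On both $\ker\Phi$ and $\operatorname{coker}\Phi$, the second term of $D$ vanishes. So these two complexes have differential $1\otimes d$ and are contracted by $1\otimes h$. It follows that $K^\bullet\to\operatorname{im}\Phi$ and $\operatorname{im}\Phi\to K^\bullet$ are quasi-isomorphisms, and so is their composite $\Phi$.

Finally, each of the groups \eqref{eq:ident} is killed by a power of $p$, since $A_I$ is a finite $p$-group. Hence $H(R)$ is $p$-complete, and we may test $\varphi-p$ on the homotopy groups of $H(R)/p$. There it is the difference of an automorphism and a nilpotent endomorphism commuting with it, and so it is invertible.
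\end{proof}

This proves Theorem~\ref{thm:C}.

\section{Strict units and spherical group rings}\label{sec:units}

In this section we combine Theorem~\ref{thm:etale} with Corollary~\ref{cor:phip} to compute the strict units of $p$-flat rings. We then assemble the primes and specialize to group rings.

\subsection{Lifting units of rank one}

\begin{theorem}\label{thm:padic}
Let $R$ be a $p$-flat $\E_\infty$-ring and let $U\subseteq(\pi_0R)^\times$ be the group of units of rank one. Then $\Gm(R)\to(\pi_0R)^\times$ is an equivalence onto $U$.
\end{theorem}

\begin{proof}
Put $G=\map(C_\infty,\gl R)$, which is the total fiber of the transfer cube of $\gl R$. Truncating the vertices gives a fiber sequence
\[
H(R)\longrightarrow G\longrightarrow Q,\qquad Q=\tfib\big(I\mapsto\tau_{\leq0}(\gl R)^{BV_I}\big),
\]
which is natural in $R$ and hence compatible with $\varphi$. By (T1) and (P3), the spectrum $Q$ is $0$-truncated, and $\pi_0Q$ is the group of units $x$ with $P(x)x^{-p}=1$. By Lemma~\ref{lem:power}, this says that $\pi_0Q=U$.

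Write $\mathcal D(E)=\map(\Z,E)$. Then $\mathcal D(Q)$ is $0$-truncated, and restriction along $\Sph\to\Z$ gives $\pi_0\mathcal D(Q)\cong U$. We obtain isomorphisms $\pi_i\mathcal D(H(R))\cong\pi_i\mathcal D(G)$ for $i\geq1$ and an exact sequence
\[
0\longrightarrow\pi_0\mathcal D(H(R))\longrightarrow\pi_0\mathcal D(G)\xrightarrow{\ u\ }U\xrightarrow{\ \partial\ }\pi_{-1}\mathcal D(H(R)).
\]
By Lemma~\ref{lem:detect}, the map $q\colon\mathcal D(G)\to\mathcal D(\gl R)$ has a section $s$ which commutes with $\varphi$. Since $q$ is induced by the projection of the cube to its initial vertex, $u(z)$ is the underlying unit of the strict unit $q(z)$. Taking $z=s(y)$ shows that the underlying unit of any strict unit $y$ is $u(s(y))$, and in particular lies in $U$.

Let $y\in\pi_i\mathcal D(\gl R)$, where either $i\geq1$, or $i=0$ and the underlying unit of $y$ is $1$. Then $s(y)$ lies in the subgroup $\pi_i\mathcal D(H(R))$. By Corollary~\ref{cor:phip} it is killed by $\varphi-p$. But $\varphi-p$ is invertible on this subgroup by Theorem~\ref{thm:etale}. So $s(y)=0$, and hence $y=0$. This shows that $\Gm(R)$ is discrete and injects into $U$.

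Conversely, let $x\in U$. Then $(\varphi-p)\partial x=\partial(\varphi(x)x^{-p})=0$, so $\partial x=0$ by Theorem~\ref{thm:etale}. Thus $x=u(z)$ for some $z$, and $q(z)$ is a strict unit with underlying unit $x$.
\end{proof}

For any $\E_\infty$-ring $R$ and any abelian group $A$, adjunction gives
\begin{equation}\label{eq:adj}
\Map_{\CAlg}(\Sph[A],R)\simeq\Map_{\Sp}(A,\gl R)\simeq\Map_{\Mod_\Z}\big(A,\tau_{\geq0}\map(\Z,\gl R)\big).
\end{equation}
If $\Gm(R)$ is discrete, the right hand side is the set $\Hom(A,\Gm(R))$. For $p$-flat $R$, a homomorphism $A\to U$ is the same as a ring map $\Z[A]\to\pi_0R$ which commutes with the Frobenius lifts, where $\Z[A]$ carries the lift $a\mapsto a^p$. This completes the proof of Theorem~\ref{thm:B}.

\begin{example}
For a perfect $\F_p$-algebra $k$, the ring $\mathbb W(k)$ is $p$-flat and $\varphi$ induces the Witt vector Frobenius on $W(k)$. A unit of rank one satisfies $x=\varphi^{-n}(x)^{p^n}$ for all $n$, so the units of rank one are exactly the Teichm\"uller representatives. We recover Carmeli's equivalence $\Gm(\mathbb W(k))\simeq k^\times$.
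\end{example}

\begin{example}\label{ex:prufer}
Let $B=\Z/p^\infty$ and $R=\Sph[B]^\wedge_p$. We claim that \emph{every} unit $v$ of the local ring $\F_p[B]$ is the reduction of a strict unit of $R$. The Frobenius of $\F_p[B]$ is surjective, so we can choose $v_n$ with $v_0=v$ and $v_{n+1}^p=v_n$. Choose lifts $\tilde v_n\in\pi_0R$ and let $x=\lim_n\tilde v_n^{\,p^n}$, as in the construction of Teichm\"uller representatives. Then $x$ reduces to $v$. Since $\varphi(\tilde v_n)\equiv\tilde v_n^{\,p}$ modulo $p$, we also have $\varphi(x)=x^p$, and Theorem~\ref{thm:padic} applies. So $\Gm(R)$ is much larger than $\F_p^\times\times B$.
\end{example}

\begin{remark}
Neither flatness nor invertibility can be dropped. For the split square zero extension $R=\Sph_p\oplus\Sigma\F_p$, the group $\pi_1\Gm(R)$ contains $\F_p$. For the monoid ring $\Sph[t]$ and the $p$-flat ring $R=\Sph_p[t]/t^2$, the space $\Map_{\CAlg}(\Sph[t],R)$ is not discrete. Indeed, rescaling the weight one summand of $R$ exhibits $\Omega^\infty\Sph_p$ as a retract of it.
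\end{remark}

\subsection{Integral strict units}

If $R$ is a flat $\E_\infty$-ring, then $R^\wedge_p$ is $p$-flat for every prime $p$. We denote its Frobenius by $\varphi_p$.

\begin{theorem}\label{thm:integral}
Let $R$ be a flat $\E_\infty$-ring. Then $\Gm(R)$ is the discrete group of those $x\in(\pi_0R)^\times$ whose image in $\pi_0R^\wedge_p$ satisfies $\varphi_p(x)=x^p$ for every prime $p$.
\end{theorem}

\begin{proof}
By the Atiyah--Hirzebruch spectral sequence, $\pi_jR\cong\pi_j\Sph\otimes\pi_0R$. So $\pi_0R$ is torsion-free, and $\pi_jR$ has finite exponent for $j\geq1$. It follows that $\pi_jR\to\prod_p\pi_jR^\wedge_p$ is bijective for $j\geq1$. Therefore
\[
\gl R\simeq(\pi_0R)^\times\times_{\prod_p(\pi_0R^\wedge_p)^\times}\prod_p\gl R^\wedge_p.
\]
Now apply $\Map_{\Sp}(\Z,-)$ and use Theorem~\ref{thm:padic} at each prime.
\end{proof}

For a commutative monoid $M$, let $\psi^n$ be the ring endomorphism of $\Z[M]$ induced by $m\mapsto m^n$.

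\begin{corollary}\label{cor:monoid}
For every commutative monoid $M$, the space $\Gm(\Sph[M])$ is the discrete group of units $x\in\Z[M]$ with $\psi^p(x)=x^p$ for all primes $p$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:integral} with Proposition~\ref{prop:monoid}, using that $\Z[M]$ injects into its $p$-completion.
\end{proof}

It remains to identify these units for a group. We use the classical character argument for torsion units in integral group rings.

\begin{lemma}\label{lem:characters}
Let $B$ be an abelian group and let $x\in\Z[B]$ be a nonzero element with $\psi^p(x)=x^p$ for all primes $p$. Then $x\in B$.
\end{lemma}

\begin{proof}
Write $x=\sum_ba_bb$. Since the $\psi^p$ are ring maps, we have $\psi^n(x)=x^n$ for all $n\geq1$. For every character $\chi\colon B\to S^1$ we get
\[
|\chi(x)|^n=|\chi(\psi^n(x))|\leq\sum_b|a_b|
\]
for all $n$, and hence $|\chi(x)|\leq1$. Integrating over the compact group of characters gives
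\[
\sum_ba_b^2=\int|\chi(x)|^2\,d\chi\leq1.
\]
So $x=\pm b$ for some $b\in B$, and the equation $\psi^2(x)=x^2$ excludes the minus sign.
\end{proof}

We can now answer the question from the introduction.

\begin{theorem}
For every abelian group $B$, the natural map $B\to\Gm(\Sph[B])$ is an equivalence. Consequently, the functor $B\mapsto\Sph[B]$ from abelian groups to $\E_\infty$-rings is fully faithful.
\end{theorem}

\begin{proof}
The first claim follows from Corollary~\ref{cor:monoid} and Lemma~\ref{lem:characters}. By \eqref{eq:adj}, the space $\Map_{\CAlg}(\Sph[A],\Sph[B])$ is then the set $\Hom(A,B)$, where a map corresponds to its effect on $A\subseteq\pi_0\Sph[A]$. This is inverse to the map in Theorem~\ref{thm:A}.
\end{proof}

In particular, every $\E_\infty$-ring map between spherical group rings of abelian groups is homotopic to one which respects the coalgebra structures. The same computation applies to the coordinate rings of affine toric varieties over the sphere.

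\begin{corollary}
Let $M$ be a cancellative commutative monoid and $A$ an abelian group. Then $\Map_{\CAlg}(\Sph[A],\Sph[M])\simeq\Hom(A,M^\times)$.
\end{corollary}

\begin{proof}
The ring $\Z[M]$ embeds in the group ring of the group completion of $M$. By Corollary~\ref{cor:monoid} and Lemma~\ref{lem:characters}, a strict unit and its inverse therefore both lie in $M$. So $\Gm(\Sph[M])\simeq M^\times$, and we conclude by \eqref{eq:adj}.
\end{proof}

\end{document}
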